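\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}

\begin{document}
\title{Formal and biholomorphic equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that formal equivalences between families of real-analytic
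$N$-submanifolds, holomorphic self-maps and vector fields in $(\C^N,0)$
converge, provided their leading terms leave no logarithmically homogeneous
plurisubharmonic function invariant. In the presence of first integrals we
obtain an approximation theorem. As a consequence, formal symplectic equivalence
implies analytic equivalence for Hamiltonians with almost any leading term of
degree at least four. We also prove convergence at a large class of complex
tangents of any dimension $p\ge2$.
\end{abstract}
\maketitle

\section{Introduction}

Two analytic germs can be compared by a biholomorphic map, by a formal map, or
by maps matching them up to each finite order. Zaitsev \cite{Z} proved that the
last two comparisons agree for arbitrary families of real-analytic sets,
self-maps or vector fields. The main remaining question is when they agree with
the first. They do for vector fields in the Poincar\'e domain, for real
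submanifolds at points in general position \cite{BRZ}, for CR manifolds of
finite type \cite{BMR} and at elliptic complex tangents of surfaces
\cite{MW,HY}. In general they do not at hyperbolic complex tangents \cite{MW}
or for nonminimal hypersurfaces \cite{KS}. For more degenerate singularities,
the closest convergence theorems we know rely on dimension two \cite{CM}, on
small divisor estimates \cite{LS}, on a full group of deck transformations
\cite{GS,GS2}, or on complete integrability \cite{Zu}.

Here we give one sufficient condition for all three kinds of germs, in any
dimension and for leading terms of any degree (Theorem~\ref{main}). It requires
that the leading terms have no invariant plurisubharmonic potential. For a
diagonal linear vector field, this is exactly Poincar\'e's condition. In
general it holds as soon as a single contracted orbit spans a Zariski dense
cone (Proposition~\ref{dense}). If the germs have first integrals, the condition
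is needed only on the cone where their leading terms vanish
(Theorem~\ref{approx}).

There are two applications. In \S\ref{ham} we show that the formal and the
analytic symplectic classification coincide for all Hamiltonians with almost
any given leading term of degree $d\ge4$, in $n\ge2$ degrees of freedom. No
integrability is assumed. In \S\ref{cr} we prove convergence for real
$n$-manifolds in $\C^n$ at complex tangents of any dimension $p\ge2$. There the
quadratic part is generic with at least one non-hyperbolic multiplier, and the
higher order terms avoid a set of infinite codimension.

Our condition is not necessary, and complex tangents with only hyperbolic
multipliers are left open. The proof borrows from deformation theory the scheme
of a finite-dimensional reduction followed by Artin's theorem (see
e.g.\ \cite{W}). The condition plays the role that positivity of the normal
bundle has in the convergence theory of formal embeddings \cite{H}.

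\section{Preliminaries}\label{prelim}

\subsection{Families and principal parts}
By a \emph{family} $\cX$ we mean an indexed collection, possibly infinite, of
germs at $0\in\C^N$ of the following kinds:
\begin{enumerate}
\item ideals in $\C\{z,\bar z\}$ with $N$ given generators
$\rho=(\rho^1,\dots,\rho^N)$, such as the ideal of a real-analytic submanifold
of real dimension $N$;
\item holomorphic self-maps $f$ fixing $0$;
\item holomorphic vector fields $X$ vanishing at $0$.
\end{enumerate}
A \emph{formal equivalence} between two families with the same index set is an
invertible formal map $\Phi\colon(\C^N,0)\to(\C^N,0)$ taking each member to the
member with the same index. Ideals are compared after completion.

Fix positive integer weights $\alpha_i$ and put
$\delta_t(z):=(t^{\alpha_1}z_1,\dots,t^{\alpha_N}z_N)$. For a function $g$, a
vector field $X$ and a self-map $f$ we write
\[
g_\eps(z,\zeta):=\eps^{-\kappa}g(\delta_\eps z,\delta_\eps\zeta),\quad
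X_\eps:=\eps^{-\kappa}\delta_\eps^*X,\quad
f_\eps:=\delta_\eps^{-1}\circ f\circ\delta_\eps,
\]
where $\zeta$ stands for $\bar z$ and $\kappa$ is the lowest weight occurring in
$g$ or $X$ respectively. We only admit self-maps for which $f_\eps$ has no
negative powers of $\eps$. This is automatic if all weights are $1$. The
rescaled objects are holomorphic near $\{\eps=0\}$. Their values $g_0,X_0,f_0$
at $\eps=0$ are the \emph{principal parts}.

Points $a,b\in\C^N$ are related by a \emph{move} if, possibly after exchanging
them, one of the following holds for a member of $\cX$:
\begin{enumerate}
\item $\rho_0(a,\bar b)=0$, and $\partial\rho_0/\partial z$,
$\partial\rho_0/\partial\zeta$ are invertible at $(a,\bar b)$;
\item $b=f_0(a)$ and $df_0(a)$ is invertible;
\item $b=\exp(\theta X_0)(a)$ for some $\theta\in\C$.
\end{enumerate}
Each move extends to a local holomorphic or antiholomorphic diffeomorphism
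whose graph consists of moves. If $(a,b)$ is a move, so is
$(\delta_ta,\delta_{\bar t}b)$ in case (1), and $(\delta_ta,\delta_tb)$ in the
other cases.

\subsection{The convergence condition}
We allow $\cX$ to have $k$ holomorphic first integrals $F=(F^1,\dots,F^k)$,
where $0\le k<N$. For $k>0$ this means that $\cX$ consists of self-maps and
vector fields with $F\circ f=F$ and $XF=0$, and that $F(0)=0$. Let
$Y:=\{F_0=0\}$ and let $Y^*\subset Y$ be the set where $dF_0$ has rank $k$.
We always assume that $Y^*$ is dense in $Y$. For $k=0$ we have $Y=Y^*=\C^N$.

\begin{Def}
An \emph{invariant potential} is a plurisubharmonic function
$u\colon Y^*\to[-\infty,\infty)$, not identically $-\infty$, such that
\[
u(\delta_tz)=u(z)+\log|t|\quad(t\in\C^*),\qquad
u(a)=u(b)\ \text{ for every move}.
\]
(We allow $u\equiv-\infty$ on some components.) If there is no invariant
potential, we say that $\cX$ satisfies \emph{condition} (P) on $Y$.
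\end{Def}

\begin{Thm}\label{main}
Let $\cX$ satisfy {\rm(P)} on $\C^N$. Then every formal equivalence between
$\cX$ and any other family converges.
\end{Thm}

Combined with \cite{Z}, this shows that for such families of submanifolds, of
self-maps or of vector fields, equivalence of every finite order implies
biholomorphic equivalence. With first integrals, divergent equivalences do
occur: take $\exp(\phi(F)X)$ with $\phi$ divergent. However, we have:

\begin{Thm}\label{approx}
Let $\cX$ have first integrals $F$ and satisfy {\rm(P)} on $Y$. Let $\Phi$ be a
formal equivalence between $\cX$ and another family. Then for every $l$ there
is a biholomorphic equivalence $\Psi$ with the same $l$-jet as $\Phi$.

Moreover, given any collection of pairs $(\eta,\eta')$ of holomorphic forms of
degrees $\ge0$ with
\begin{equation}\label{forms}
dF^1\wedge\dots\wedge dF^k\wedge(\Phi^*\eta'-\eta)=0,
\end{equation}
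$\Psi$ can be chosen to satisfy the same equations. If $\Phi$ and all the data
have real coefficients, $\Psi$ can be chosen real.
\end{Thm}

\begin{Exa}
Let $X_0=\sum\lambda_jz_j\partial_{z_j}$, with all weights $1$. If
$\sum c_j\lambda_j=0$ with $c_j\ge0$ and $\sum c_j=1$, then $\sum c_j\log|z_j|$
is an invariant potential. Otherwise every trajectory accumulates at $0$, where
$u=-\infty$, and (P) holds. The Bishop quadrics
$w=|z|^2+\gamma(z^2+\bar z^2)$ have the invariant potential $\frac12\log|w|$, in
accordance with the divergent examples of \cite{MW}.
\end{Exa}

\section{Invariant potentials and Lelong numbers}\label{pot}

This section explains how (P) is used and how it is verified.

A \emph{disc} is a map $h$ into $Y^*$ that is holomorphic near the closed unit
disc. It can be deformed within the level sets of $F_\eps$. Indeed, choose a
holomorphic right inverse $S(\lambda)$ of $dF_0(h(\lambda))$. For $(\eps,z)$
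near $(0,h(0))$, the implicit function theorem gives a unique small
$v=v(\lambda,\eps,z)$ such that
$h_{\eps,z}(\lambda):=h(\lambda)+z-h(0)+S(\lambda)v$ satisfies the first of the
identities
\begin{equation}\label{disc}
F_\eps(h_{\eps,z}(\lambda))=F_\eps(z),\qquad h_{\eps,z}(0)=z,\qquad
h_{0,h(0)}=h.
\end{equation}
The other two follow from uniqueness.

\begin{Lem}\label{fill}
Assume {\rm(P)}. Let $U\subset Y^*$ contain all points of $Y^*$ near $0$, be
closed under moves, and contain the center of every disc whose boundary lies in
$U$. Then $U=Y^*$.
\end{Lem}

\begin{proof}
Let $U_0\subset U$ be the intersection of $Y^*$ with a small ball about $0$.
Obtain $U_{j+1}$ from $U_j$ by adding all points related to $U_j$ by a move and
all centers of discs with boundary in $U_j$. By induction and \eqref{disc}, each
$U_j$ is open and satisfies $\delta_tU_j\subset U_j$ for $0<|t|\le1$. The union
$V\subset U$ has the same two properties and is closed under both operations.

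Put $u(z):=\inf\{\log t: t>0,\ z\in\delta_tV\}$. Then $u<\infty$ and
$\{u<\log t\}=\delta_tV$. Hence $u$ is upper semicontinuous, invariant under
moves, and satisfies $u\circ\delta_t=u+\log|t|$. Let $h$ be a disc and $g$ a
polynomial with $u\circ h<\Re g$ on the unit circle. The disc
$\lambda\mapsto\delta_{\exp(-g(\lambda))}h(\lambda)$ has its boundary in $V$,
hence also its center. Thus $u(h(0))<\Re g(0)$, and $u$ is plurisubharmonic.
By (P), $u\equiv-\infty$, that is, $V=Y^*$.
\end{proof}

We write $\nu(u,b)$ for the Lelong number of $u$ at $b$. It is invariant under
holomorphic and antiholomorphic changes of coordinates.

\begin{Thm}[Siu \cite{S}]\label{siu}
If $u\not\equiv-\infty$ is plurisubharmonic on a connected complex manifold and
$c>0$, then $\{b:\nu(u,b)\ge c\}$ is a proper analytic subset.
\end{Thm}

\begin{Lem}\label{lelong}
Let $u$ be plurisubharmonic near a closed coordinate ball $\bar\Omega$ of radius
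$2r$. Let $g$ be a map defined on $\Omega$, with Lipschitz constant
$\Lambda>1$, such that $u\circ g=u+\gamma$ for some $\gamma>0$. If all iterates
$g^j(b)$, $j\ge0$, lie in the concentric ball of radius $r$, then
$\nu(u,b)\ge\gamma/\log\Lambda$.
\end{Lem}

\begin{proof}
If $|z-b|<r\Lambda^{-j}$, then $z,g(z),\dots,g^j(z)\in\Omega$. Therefore
$u(z)\le\sup_\Omega u-j\gamma$.
\end{proof}

The \emph{orbit} of a point consists of all points obtained from it by finitely
many moves.

\begin{Pro}\label{dense}
Suppose that the orbit $O$ of a point $a\in\C^N$ contains $\delta_\tau a$ for
some $\tau\in\C^*$ with $|\tau|\ne1$, and that $\bigcup_t\delta_tO$ is Zariski
dense. Then {\rm(P)} holds on $\C^N$.
\end{Pro}

\begin{proof}
Let $u$ be an invariant potential. Composing the moves from $a$ to
$\delta_\tau a$ with $\delta_\tau^{-1}$, we get a local diffeomorphism $g$ with
$g(a)=a$ and $u\circ g=u-\log|\tau|$. Lemma~\ref{lelong}, applied to $g$ or
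$g^{-1}$, gives $c:=\nu(u,a)>0$. The set $\{\nu(u,\cdot)\ge c\}$ contains $O$
and is invariant under all $\delta_t$. By Theorem~\ref{siu} it is a proper
analytic subset. Hence a nonzero weighted homogeneous polynomial vanishes on
it, contrary to the assumption.
\end{proof}

\section{Formal solutions of fixed point equations}\label{banach}

Our second tool reduces certain equations in Banach spaces to finitely many
unknowns. Let $\cB$ be the space of bounded holomorphic maps from the unit
polydisc $\Delta\subset\C^m$ into a finite-dimensional vector space. For
$\psi\in\cB$, let $j^l\psi$ be its Taylor polynomial of order $l$ at $0$.

\begin{Lem}\label{reduce}
Let $\cK\colon(\C^{k+1}\times\cB,(0,\psi^0))\to(\cB,\psi^0)$ be a holomorphic
germ such that $\partial_\psi\cK(0,\psi^0)$ is compact. For every large $l$
there is a $\cB$-valued holomorphic germ $\beta$ at $(0,j^l\psi^0)$ with the
following property. Every formal series $\hat\psi\in\cB[[s]]$ with
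$\hat\psi(0)=\psi^0$ and $\hat\psi(s)=\cK(s,\hat\psi(s))$ satisfies
\[
\hat\psi(s)=\beta(s,j^l\hat\psi(s)).
\]
\end{Lem}

\begin{proof}
The operator $T:=\id-\partial_\psi\cK(0,\psi^0)$ is Fredholm. For large $l$,
the map $j^l$ is injective on its kernel. Then $(T,j^l)$ is injective and
Fredholm, so it has a bounded left inverse $S$. By the implicit function
theorem, the equation
\[
S\big(\psi-\cK(s,\psi),\,j^l\psi-x\big)=0
\]
has a holomorphic solution $\psi=\beta(s,x)$. The series $\hat\psi(s)$ solves it
for $x=j^l\hat\psi(s)$, and formal solutions with constant term $\psi^0$ are
unique.
\end{proof}

We shall also use Artin's theorem \cite{A}: over $\R$ or $\C$, every formal
solution $\hat x(s)$ of a system of convergent equations $Q(s,x)=0$ agrees up to
any given order with a convergent solution. Since rings of convergent series
are Noetherian, the system may be infinite.

\section{Formal and biholomorphic equivalences}\label{proof}

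We prove Theorems~\ref{main} and \ref{approx} together. The aim is to express
$\Phi$ on a large domain through its values on a smaller one, which gives an
equation as in Lemma~\ref{reduce}.

\subsection{Rescaling}
Transforming the target family by the inverse of a high order Taylor polynomial
of $\Phi$, we may assume that
\[
\Phi_\eps:=\delta_\eps^{-1}\circ\Phi\circ\delta_\eps=\id+O(\eps).
\]
This is a formal series in $\eps$ with coefficients polynomial in $z$. The
target maps $f'$ and vector fields $X'$ now have the same principal parts as
$f$ and $X$. For an ideal, the series $\rho\circ\Phi^{-1}$ lie in the completed
target ideal. Approximating them, we find convergent elements $\rho'$ of the
target ideal with $\rho'_0=\rho_0$.

Put $m:=N-k$. Choose weighted homogeneous polynomials $G=(G^1,\dots,G^m)$ such
that $(G,F_0)$ vanishes only at $0$, and a homogeneous basis $e_1,\dots,e_\mu$
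of $\C[z]/(G,F_0)$. For $k=0$ take $G=\id$ and $e_1=1$. The $e_j$ form a free
basis of $\C[z]$ over $\C[G,F_0]$. By the preparation theorem they also form a
free basis of $\C[[z]]$ over $\C[[G,F]]$, and of the formal or convergent series
in $(\eps,z)$ over those in $(\eps,G,F_\eps)$.

Write $\Phi=\sum_j\phi_j(G,F)e_j$ and rescale. With $s=(\eps,c)\in\C\times\C^k$
we obtain
\begin{equation}\label{expand}
\Phi_\eps(z)=\sum_j\hat\psi_j(s)(G(z))\,e_j(z),\qquad s=(\eps,F_\eps(z)).
\end{equation}
In each component of $\hat\psi_j(s)(y)$, every monomial in $(y,c)$ occurs with a
single power of $\eps$, which differs from its weight by a constant. These
powers are nonnegative, because the principal parts of the products
$G^\gamma F^{\gamma'}e_j$ are linearly independent. It follows that
$\hat\psi=(\hat\psi_j)$ is a series in $s$ with coefficients polynomial in $y$,
and that
\begin{equation}\label{poly}
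\text{each coefficient of $\hat\psi$ in $(y,c)$ is a polynomial in $\eps$.}
\end{equation}
We regard $\hat\psi$ as an element of $\cB[[s]]$ and put $\psi^0:=\hat\psi(0)$.
If $\cX$ contains ideals, then $k=0$. In that case we double the number of
components and set $\hat\psi:=(\Phi_\eps,\bar\Phi_\eps)$, where the bar
conjugates the coefficients.

\subsection{Propagation}
For $a\in Y^*$, the functions $s=(\eps,F_\eps(z))$ are part of a coordinate
system $(s,v)$ at $(0,a)\in\C\times\C^N$. Identities near $a$ are understood as
identities of formal series in $s$ whose coefficients are holomorphic in $v$ on
a common neighborhood. Call $a$ \emph{reached} if there is a holomorphic germ
$K$ at $(0,a,\psi^0)\in\C\times\C^N\times\cB$ with
\begin{equation}\label{reach}
\Phi_\eps(z)=K(\eps,z,\hat\psi(s))\quad\text{near }a.
\end{equation}
The same $K$ then serves all nearby points of $Y^*$.

\begin{Lem}\label{all}
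Every point of $Y^*$ is reached.
\end{Lem}

\begin{proof}
We check the assumptions of Lemma~\ref{fill}. By \eqref{expand}, all points with
$G(a)\in\Delta$ are reached.

Consider a move from $a$ to $b$ of the second or third kind. Let
$(g_\eps,g'_\eps)$ be the pair $(f_\eps,f'_\eps)$ or
$(\exp\theta X_\eps,\exp\theta X'_\eps)$. These are local biholomorphisms
depending holomorphically on $\eps$, and
\[
\Phi_\eps\circ g_\eps=g'_\eps\circ\Phi_\eps,\qquad F_\eps\circ g_\eps=F_\eps
\quad\text{near }a.
\]
For flows, the first identity follows from uniqueness for ordinary differential
equations modulo each power of $\eps$. Hence a formula \eqref{reach} at one of
the points $a,b$ gives such a formula at the other.

For a move of the first kind, the equations $\rho_\eps=0$ and $\rho'_\eps=0$
define near $(a,\bar b)$ graphs of local biholomorphisms $\zeta=g_\eps(z)$ and
$\zeta=g'_\eps(z)$. Up to a power of $\eps$, the components of
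$\rho'_\eps(\Phi_\eps,\bar\Phi_\eps)$ lie in the ideal generated by $\rho_\eps$
in $\C[z,\zeta][[\eps]]$. So they vanish on the first graph, which means
\[
\bar\Phi_\eps\circ g_\eps=g'_\eps\circ\Phi_\eps\quad\text{near }a.
\]
As $\hat\psi$ contains both $\Phi_\eps$ and $\bar\Phi_\eps$, conjugation turns a
formula \eqref{reach} for $\Phi_\eps$ at $b$ into one for $\bar\Phi_\eps$ at
$\bar b$, and conversely. Again $a$ is reached if and only if $b$ is.

Finally, let $h$ be a disc whose boundary points are reached. Divide the circle
into finitely many small arcs $I_i$, so that one germ $K_i$ serves
$h(\bar I_i)$. By \eqref{disc} and the mean value property, applied to each
coefficient of $\Phi_\eps$, we have near $h(0)$
\[
\Phi_\eps(z)=\sum_i\int_{I_i}K_i\big(\eps,h_{\eps,z}(\lambda),\hat\psi(s)\big)
\frac{|d\lambda|}{2\pi}.
\]
Thus $h(0)$ is reached.
\end{proof}

\subsection{The fixed point equation}
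Since $Y^*$ is dense in $Y$, there is a polynomial $D\ne0$ on $\C^m$ with the
following property. If $D(y)\neq0$, the fiber $(G,F_0)^{-1}(y,0)$ consists of
$\mu$ points at which $(G,F_0)$ is locally biholomorphic. Choose
$2<R_1\ll\dots\ll R_m$ so that one monomial of $D$ dominates the sum of the
others on the torus $\mathbb T:=\{|y_i|=R_i\}$. Then $D$ has no zeros on
$\mathbb T$.

For small $s$ and $y$ near a point of $\mathbb T$, let
$z_1(s,y),\dots,z_\mu(s,y)$ be the corresponding solutions of $G=y$, $F_\eps=c$.
The matrix $(e_j(z_i(s,y)))$ is invertible. We may therefore solve
\eqref{expand} for $\hat\psi(s)(y)$ in terms of the $\Phi_\eps(z_i(s,y))$. By
Lemma~\ref{all} we obtain, locally along $\mathbb T$,
\[
\hat\psi(s)(y)=\tilde K(s,y,\hat\psi(s))
\]
with $\tilde K$ holomorphic. Divide $\mathbb T$ into finitely many small pieces,
use one such $\tilde K$ on each, and set
\[
\cK(s,\psi)(y'):=\frac1{(2\pi i)^m}\int_{\mathbb T}
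\frac{\tilde K(s,y,\psi)\,dy}{(y_1-y'_1)\cdots(y_m-y'_m)}.
\]
Cauchy's formula for the polynomial coefficients of $\hat\psi$ gives
$\hat\psi(s)=\cK(s,\hat\psi(s))$. The germ $\cK$ is holomorphic with values in
the bounded holomorphic maps on $2\Delta$, and restriction from $2\Delta$ to
$\Delta$ is compact. Hence Lemma~\ref{reduce} yields, for all large $l$,
\begin{equation}\label{beta}
\hat\psi(s)=\beta(s,\hat x(s)),\qquad\hat x(s):=j^l\hat\psi(s).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Here $s=\eps$, and $\hat x$ is a polynomial by \eqref{poly}. By \eqref{beta},
the series $\Phi_\eps$ converges uniformly on $\Delta$ for small $\eps$. Hence
$\Phi$ converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{approx}]
For $\psi\in\cB$ put $\Psi_\psi:=\sum\psi_j(G)e_j$, and consider the expressions
\begin{equation}\label{expr}
\begin{gathered}
d\Psi_\psi\cdot X_\eps-X'_\eps\circ\Psi_\psi,\qquad
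\Psi_\psi\circ f_\eps-f'_\eps\circ\Psi_\psi,\\
dF^1_\eps\wedge\dots\wedge dF^k_\eps\wedge
(\Psi_\psi^*\delta_\eps^*\eta'-\delta_\eps^*\eta).
\end{gathered}
\end{equation}
They involve only operations along the level sets of $F_\eps$. So if $\psi$ is
replaced by a series in $(\eps,F_\eps(z))$, it does not matter whether we
substitute before or after forming them.

For $\psi=\beta(s,x)$, each component of \eqref{expr} is a holomorphic germ
$Q(s,x,z)$ at $(0,\hat x(0),0)$. By the preparation theorem,
\[
Q(s,x,z)\equiv\sum_jQ_j(s,x,G(z))\,e_j(z)\mod(F_\eps(z)-c)
\]
with convergent $Q_j(s,x,y)$. Let $x(s)$ be a formal or convergent series with
$x(0)=\hat x(0)$. By freeness, $Q(s,x(s),z)$ vanishes for $c=F_\eps(z)$ if and
only if all Taylor coefficients in $y$ of all $Q_j(s,x(s),y)$ vanish. Together
with $j^l\beta(s,x)=x$, this is a system of convergent equations in $(s,x)$,
and $\hat x(s)$ solves it.

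By \eqref{poly},
\[
\hat x(s)=x^*(s)+\sum_{|\gamma|=l+1}c^\gamma\hat x_\gamma(s)
\]
with $x^*$ a polynomial. Artin's theorem, applied to the unknowns $x_\gamma$,
gives a convergent solution $x(s)\equiv\hat x(s)\bmod(c)^{l+1}$. Substitute
$\psi=\beta(s,x(s))$ and $s=(\eps,F_\eps(z))$ into $\Psi_\psi$. We obtain a
holomorphic germ $\Psi(\eps,z)$ for which all expressions \eqref{expr} vanish
and whose $l$-jet in $z$ equals that of $\Phi_\eps$.

The Taylor coefficients in $z$ of \eqref{expr} are polynomials in $\eps$ and in
the Taylor coefficients of $\Psi(\eps,\cdot)$. Hence they vanish on a disc
$|\eps|<\eps_0$ that does not depend on the member of the family. For any
$\eps\ne0$ in this disc, $\delta_\eps\circ\Psi(\eps,\cdot)\circ\delta_\eps^{-1}$
is the required equivalence.

In the real case choose $G$ and $e_j$ real, so that $\hat\psi$ and $\hat x$ are
real. Add the Taylor coefficients in $y$ of $\beta(s,x)-\bar\beta(s,x)$ to the
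system, split the coefficients of all equations into real and imaginary parts,
and use Artin's theorem over $\R$ and a real $\eps$.
\end{proof}

\section{Equivalences for Hamiltonians}\label{ham}

Let $\omega$ be the standard symplectic form on $\C^{2n}$, and let all weights
be $1$. We consider Hamiltonians $H=H_0+O(|z|^{d+1})$, with $H_0$ homogeneous of
degree $d$, and denote the Hamiltonian vector fields of $H$ and $H_0$ by $X$
and $X_0$.

\begin{Thm}\label{hamthm}
Let $n\ge2$ and $d\ge4$. For all $H_0$ outside a countable union of nowhere dense
semi-algebraic sets, the following holds. Let $H=H_0+O(|z|^{d+1})$ and $H'$ be
holomorphic germs, and let $\Phi$ be a formal symplectic map with
$H'\circ\Phi=H$. Then for every $l$ there is a holomorphic symplectic map $\Psi$
with $H'\circ\Psi=H$ and the same $l$-jet as $\Phi$.

The same is true in the real-analytic category on $\R^{2n}$, with $H_0$ ranging
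over the definite forms.
\end{Thm}

An algebraic set is \emph{involutive} if its ideal is closed under the Poisson
bracket. We use the following result.

\begin{Thm}[Bernstein--Lunts \cite{BL} for $n=2$, Lunts \cite{L}]\label{lunts}
Let $n\ge2$ and $d\ge4$. For $H_0$ outside a countable union of proper algebraic
subsets, $Y=\{H_0=0\}$ contains no nonempty involutive algebraic cone other
than $Y$.
\end{Thm}

Assume that $H_0$ has an isolated critical point, so that $Y^*=Y\setminus\{0\}$
is a connected manifold. Put $Z:=X_0-\sum z_j\partial_{z_j}$. By B\'ezout's
theorem $Z$ has $(d-1)^{2n}$ zeros counted with multiplicity, and the origin is
simple. So there is a zero $a\ne0$. Since
$d\cdot H_0(a)=dH_0(a)\,a=(X_0H_0)(a)=0$, we have $a\in Y$. The tangent space
$T_aY$ is the symplectic complement $a^\perp$. As $dX_0(a)\,a=(d-1)a$, the
operator $dX_0(a)$ induces an element $\Lambda_a$ of
$\mathfrak{sp}(a^\perp/\C a)$. Let $\pm\lambda_1,\dots,\pm\lambda_{n-1}$ be its
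eigenvalues.

\begin{Pro}\label{hamP}
Let $H_0$ have an isolated critical point and satisfy the conclusion of
Theorem~\ref{lunts}. Suppose that for some zero $a\neq0$ of $Z$, no $\lambda_j$
lies in $[-1,1]$. Then $X$, with the first integral $H$, satisfies {\rm(P)} on
$Y$.
\end{Pro}

\begin{proof}
Choose $\theta$ with $\Re\theta=-1$ and $\Im\theta$ large. Then
$|\Re(\theta\lambda_j)|>1$ for all $j$. The field $Z$ is tangent to $Y$, and the
eigenvalues of $dZ(a)$ on $T_aY$ are $d-2$ and $-1\pm\lambda_j$. Hence $a$ is a
hyperbolic fixed point of $g:=\exp(\theta Z)$ on $Y$. Its local stable manifold
$W$ is a complex manifold of dimension $n$.

We have $g^*\omega=e^{-2\theta}\omega$ with $|e^{-2\theta}|>1$, whereas
$(g^j)^*\omega|_W\to0$. Thus $W$ is Lagrangian in $\C^{2n}$, and so is each
$tW$, $t\in\C^*$. If two functions vanish on a Lagrangian manifold, so does
their Poisson bracket. Therefore the Zariski closure of $\bigcup tW$ is an
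involutive cone, and must equal $Y$.

Let $u$ be an invariant potential. The point $e^\theta g(z)$ lies on the
trajectory of $X_0$ through $z$, so $u\circ g=u+1$. By Lemma~\ref{lelong}, after
shrinking $W$ there is $c>0$ with $\nu(u,\cdot)\ge c$ on $\bigcup tW$. By
Theorem~\ref{siu} and Chow's theorem, $\bigcup tW$ then lies in a proper
algebraic subcone of $Y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hamthm}]
We first show that the eigenvalue assumption fails only for a nowhere dense
semi-algebraic set of $H_0$. For fixed $a\ne0$, the forms with $X_0(a)=a$ make
up an affine space of real codimension $4n$. On it, the affine map
$H_0\mapsto\Lambda_a$ is onto. Indeed, we may add $\ell^{d-2}Q$ to $H_0$, where
$\ell$ is linear with $\ell(a)=1$ and $Q$ is any quadratic form with $a$ in its
kernel. The elements of $\mathfrak{sp}$ with an eigenvalue in $[-1,1]$ form a
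nowhere dense semi-algebraic set. So the bad pairs $(H_0,a)$ form a
semi-algebraic set of smaller dimension than the space of all $H_0$.

If $H_0$ is real and definite, then $a$ and $\bar a$ are linearly independent,
and we choose $\ell$ with $\ell(\bar a)=0$. Adding forms
$\Re(\ell^{d-1}\ell')$ with $\ell'$ linear shows that the codimension is again
$4n$. The points with $\omega(a,\bar a)=0$ lie on a real hypersurface and
contribute a set of smaller dimension. For the other points we add
$\Re(\ell^{d-2}Q)$ with $a,\bar a$ in the kernel of $Q$, and conclude as before.

Now Proposition~\ref{hamP} applies. We use Theorem~\ref{approx} for $X$, with
$F=H$ and the pairs $(H,H')$ and $(\omega,\omega)$ in \eqref{forms}. It gives a
map $\Psi$ with the required jet that conjugates the Hamiltonian vector fields
and satisfies $H'\circ\Psi=H$. The closed form $\chi:=\Psi^*\omega-\omega$
satisfies $dH\wedge\chi=0$ and $\iota_X\chi=0$. It remains to show that
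$\chi=0$.

Since the critical point of $H$ is isolated and $2n\ge4$, we have two classical
facts (see \cite{B}). A $2$-form whose product with $dH$ vanishes is divisible
by $dH$. A $1$-form $\alpha$ with $d\alpha$ divisible by $dH$ equals
$d\phi+\phi'\,dH$ for some functions $\phi,\phi'$. Applying the first fact
twice, we get $\chi=dH\wedge\alpha$ with $d\alpha$ divisible by $dH$. The second
gives $\chi=dH\wedge d\phi$. Then $\iota_X\chi=0$ means $X\phi=0$.

A homogeneous first integral $\phi_0$ of $X_0$ of degree $j>0$ must vanish on
$Y$, since otherwise $\frac1j\log|\phi_0|$ is an invariant potential. Dividing
repeatedly by $H_0$, we see that $\phi_0$ is a constant multiple of a power of
$H_0$. Apply this to the lowest order term of $\phi$, subtract the corresponding
multiple of a power of $H$, and continue. We obtain $\phi\in\C[[H]]$, whence
$\chi=0$.
\end{proof}

\section{Complex tangents of dimension at least two}\label{cr}

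Let $M\subset\C^n$ be a real-analytic submanifold of real dimension $n$ whose
complex tangent space at $0$ has dimension $p$. In suitable coordinates
$(z,w,t)\in\C^p\times\C^p\times\C^{n-2p}$, with $t=x+iy$, it is given by
\begin{equation}\label{M}
w=E(z,\bar z,x),\qquad y=f(z,\bar z,x),
\end{equation}
where $E$ and $f$ vanish to second order and
\[
E(z,\zeta,0)=q(z,\zeta)+O(3),\qquad q(z,\zeta)=A(z,\zeta)+B(\zeta).
\]
Here $A$ is bilinear and $B$ is quadratic. Let $\cQ$ be the space of all such
$q$. We call $\tau\in\C^*$ a \emph{multiplier} of $q$ if there are $z\ne0$ and
$\zeta\ne0$ with
\begin{equation}\label{mult}
A(z,\zeta)+(1+\tau)B(\zeta)=0,\qquad
\bar A(\zeta,z)+(1+\tau^{-1})\bar B(z)=0.
\end{equation}
For $p=1$ and $q=z\zeta+\gamma\zeta^2$ this reads
$2+\tau+\tau^{-1}=\gamma^{-2}$. Thus $\tau$ is the Moser--Webster eigenvalue,
and $|\tau|\ne1$ is the elliptic case. In general we call a multiplier
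\emph{non-hyperbolic} if $|\tau|\ne1$.

The next notion is modelled on the normal form of Bloom and Graham \cite{BG}.
It imposes nothing when $n=2p$.

\begin{Def}
The manifold \eqref{M} is of \emph{finite type} if, giving $z,w,t_j$ the weights
$1$, $2$ and suitable $k_j\ge2$, the following holds.
\begin{enumerate}
\item Each $f_j$ is a homogeneous polynomial $P_j$ of weight $k_j$ plus terms of
higher weight.
\item For each $k$, no nontrivial real combination of the $P_j$ with $k_j=k$
agrees on the model $\{w=q,\ y=P\}$ with the imaginary part of a holomorphic
polynomial in $z$, $w$ and the $t_i$ with $k_i<k$.
\end{enumerate}
\end{Def}

\begin{Thm}\label{crthm}
For every $p\ge2$ there is a countable union $\Sigma$ of proper real-algebraic
subsets of $\cQ$ with the following property. Let $n\ge2p$, let $M$ be of finite
type, and let its quadratic part $q\notin\Sigma$ have a non-hyperbolic
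multiplier. Then every formal equivalence between $M$ and any real-analytic
submanifold converges.
\end{Thm}

The scope of the assumptions is discussed in Remark~\ref{scope}. We include in
$\Sigma$ all $q$ for which $B$ has a nontrivial zero.

The complexified model $\cM$ has coordinates $(z,\zeta,x)$ and two finite
projections
\[
\pi_1=(z,\,q(z,\zeta),\,x+iP),\qquad\pi_2=(\zeta,\,\bar q(\zeta,z),\,x-iP).
\]
Call a point \emph{regular} if both are locally biholomorphic there. This
depends only on $(z,\zeta)$. A \emph{chain} is a finite sequence of regular
points in which consecutive points have the same image under $\pi_1$ or under
$\pi_2$. For regular $\xi$, the points $\pi_1(\xi)$ and $\overline{\pi_2(\xi)}$
are related by a move. Hence $\pi_1$ maps each chain into an orbit.

By Theorem~\ref{main} and Proposition~\ref{dense}, Theorem~\ref{crthm} follows
from the next statement, which we prove in two lemmas.
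\begin{itemize}
\item[$(*)$] Some $\xi\in\cM$ is joined by a chain to $\delta_\tau\xi$ with
$|\tau|\ne1$, and the set $O$ of all dilates of points joined to $\xi$ is Zariski
dense.
\end{itemize}

\begin{Lem}\label{base}
For a suitable $\Sigma$, statement $(*)$ holds when $n=2p$.
\end{Lem}

\begin{proof}
Replace $\bar q$ in $\pi_2$ and in \eqref{mult} by an independent $q'\in\cQ$.
Let $\cI$ be the set of all $(q,q',[z:\zeta],\tau)$ with $z,\zeta,\tau\neq0$
satisfying \eqref{mult}. These are $2p$ independent linear equations for
$(q,q')$. So $\cI$ is smooth and irreducible of dimension $2\dim\cQ$. By
\eqref{mult},
\begin{equation}\label{loop}
(z,\zeta),\quad(z,\tau\zeta),\quad(\tau z,\tau\zeta)
\end{equation}
is a chain whenever these points are regular.

Let $\cI_e\subset\cI$ be the set where \eqref{loop} is a chain and no nonzero
form of degree $e$ vanishes at all points joined to $(z,\zeta)$. Chains persist
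under small perturbations. Hence $\cI_e$ is a union, over the lengths of the
chains, of constructible sets that are open in the usual topology. If nonempty,
it contains a dense Zariski open set. Then the image of its complement lies in
a proper subvariety of $\cQ\times\cQ$, which meets $\{q'=\bar q\}$ in a proper
real-algebraic subset. We put these subsets into $\Sigma$. It thus suffices to
find one point of $\cI$ lying in all $\cI_e$.

We take quadrics with linear deck transformations, as in \cite{GS}:
\[
q_j=\zeta_j^2+2\zeta_j(Lz)_j,\qquad q'_j=z_j^2+2z_j(L'\zeta)_j,
\]
where the entries of the matrices $L,L'$ are algebraically independent over
$\Q$. Let $e_j$ and $e'_j$ be the coordinate vectors of $\zeta_j$ and $z_j$.
Put $\ell_j:=\zeta_j+(Lz)_j$ and $\ell'_j:=z_j+(L'\zeta)_j$. The reflections
\[
\sigma_j:=\id-2e_j\otimes\ell_j,\qquad\sigma'_j:=\id-2e'_j\otimes\ell'_j
\]
preserve $\pi_1$ and $\pi_2$ respectively. The regular points are those where no
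$\ell_j$ or $\ell'_j$ vanishes. Let $\Gamma$ be the group generated by these
reflections.

Let $v=(z,\zeta)$ be an eigenvector of
$\sigma'_1\cdots\sigma'_p\sigma_1\cdots\sigma_p$ with eigenvalue $\tau$. This
means
\[
2Lz+(1+\tau)\zeta=0,\qquad 2L'\zeta+(1+\tau^{-1})z=0,
\]
which implies \eqref{mult}. The characteristic polynomial is
$\det((\tau+1)^2-4\tau L'L)$. For suitable rational $L,L'$ it specializes to
$\tau^p((\tau+\tau^{-1})^p-2)$. The latter is irreducible over $\Q$, since a
solution of $\tau+\tau^{-1}=2^{1/p}$ is not real and so has degree $2p$. Hence
the characteristic polynomial is irreducible over the field $\Q(L,L')$, and $v$
lies in no hyperplane defined over this field. Consequently $z,\zeta\ne0$, and
all points of $\Gamma v$ are regular and joined to $v$.

It remains to see that $\Gamma v$ is Zariski dense. Let $\mathfrak g$ be the Lie
algebra of the Zariski closure of $\Gamma$. The element $h=\sigma_j\sigma'_i$ is
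diagonalizable with eigenvalues $\lambda,\lambda^{-1},1,\dots,1$, where
$\lambda+\lambda^{-1}=4L_{ji}L'_{ij}-2$ is transcendental. So $\mathfrak g$
contains
\[
T:=\tfrac14(h-h^{-1})=L_{ji}\,e_j\otimes\ell'_i-L'_{ij}\,e'_i\otimes\ell_j.
\]
For $k\ne j$ it therefore also contains
\[
\tfrac12(T-\sigma_kT\sigma_k)
=L_{ji}L'_{ik}\,e_j\otimes\ell_k-L'_{ij}L_{ki}\,e_k\otimes\ell_j.
\]
For $i=1,2$ these two combinations are linearly independent. Thus
$e_j\otimes\ell_k\in\mathfrak g$, and symmetrically
$e'_j\otimes\ell'_k\in\mathfrak g$. Since $v$ is regular and $p\ge2$, we get
$\mathfrak gv=\C^{2p}$, as required.
\end{proof}

The passage to $n>2p$ uses an argument of Kolchin--Ostrowski type.

\begin{Lem}
If $(*)$ holds for the quadric $w=q$ in $\C^{2p}$, then it holds for every model
of finite type with quadratic part $q$.
\end{Lem}

\begin{proof}
We add the variables $t_j$ in order of increasing weight. Suppose $(*)$ holds for
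the model $\cM'$ formed with the $t_j$ of weight less than $k$. Let $R$ be its
polynomial ring and $R_1,R_2\subset R$ the subrings pulled back by
$\pi_1,\pi_2$. Denote their fraction fields by $K,K_1,K_2$.

A homogeneous element of $R_1\cap R_2$ of positive weight is constant along
chains. It therefore vanishes at $\xi$, and then on $O$. Thus $R_1\cap R_2=\C$.
This implies
\begin{equation}\label{fields}
h_1\in K_1,\ h_2\in K_2,\ h_1-h_2\in R\quad\Longrightarrow\quad
h_1\in R_1,\ h_2\in R_2.
\end{equation}
Indeed, since $\pi_i$ is finite, a reduced fraction in $K_i$ stays reduced in
$K$. So the denominators of $h_1$ and $h_2$ are proportional and lie in
$R_1\cap R_2$. In particular, $K_1\cap K_2=\C$.

Now let $t$ and $P$ denote only the components of weight $k$. On the enlarged
model we use coordinates $(\xi',t)$ with $\xi'\in\cM'$. Its projections are
$(\pi_1(\xi'),t)$ and $(\pi_2(\xi'),t-2iP(\xi'))$. Every chain in $\cM'$ lifts
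from any initial value of $t$, and changes $t$ by a constant. Let $c$ be this
constant for the chain from $\xi$ to $\delta_\tau\xi$. Solving $t+c=\tau^kt$, we
obtain a point joined to its image under $\delta_\tau$. The corresponding set
$\tilde O$ projects onto $O$.

Suppose $\tilde O$ is not dense. Then the polynomials vanishing on it generate a
nonzero proper ideal $J\subset K[t]$. We claim that $J$ is generated by elements
of $K_1[t]$. Let $g\in R[t]$ vanish on $\tilde O$, and expand it in a free basis
of $R$ over $R_1$, with coefficients $g^\alpha\in R_1[t]$. Choose $0\ne D\in R_1$
such that all fibers of $\pi_1$ with $D\ne0$ consist of regular points. Where
$D\neq0$, the set $\tilde O$ is a union of whole fibers. Hence all $Dg^\alpha$
vanish on $\tilde O$, which proves the claim. In the same way, $J$ is generated
by elements of $K_2[t-2iP]$.

Fix a monomial order refining the degree in $t$. Let $g=g_e+g_{e-1}+\dots$ be the
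unique monic element of $J$ with the least leading monomial, split by degree.
Here $e\ge1$. Initial ideals are unchanged by field extensions, and leading
monomials are unchanged by translations of $t$. So $g(t)$ has coefficients in
$K_1$, and $g(t+2iP)$ has coefficients in $K_2$. It follows that $g_e$ has
constant coefficients and that
\[
g_{e-1}+2i\sum_jP_j\,\partial g_e/\partial t_j\in K_2[t].
\]
A suitable coefficient of this polynomial gives $\sum c_jP_j\in K_1+K_2$ with
constants $c_j$, not all zero. By \eqref{fields}, $\sum c_jP_j\in R_1+R_2$.
Conjugation on the real model fixes each $P_j$ and exchanges $R_1$ and $R_2$. We
may therefore take the $c_j$ real, and then $\sum c_jP_j=\Im h$ for some
$h\in R_1$. This contradicts finite type.
\end{proof}

This completes the proof of Theorem~\ref{crthm}.

\begin{Rem}\label{scope}
The point of $\cI$ constructed in Lemma~\ref{base} is isolated in its fiber over
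$\cQ\times\cQ$. So the projection is dominant, and almost every $q$ has a
multiplier $\tau\ne-1$. Replacing $B$ by $rB$, with $r>0$, divides
$2+\tau+\tau^{-1}$ by $r^2$. For small $r$ there is thus a non-hyperbolic
multiplier.

Finite type can be achieved, without changing $q$, outside a set of infinite
codimension. Start with all $t_j$ of weight $2$. Whenever a real combination of
the $P_j$ of the current weight $k$ equals $\Im h$, subtract $h$ from the same
combination of the $t_j$ and raise its weight. The process fails to stop only
if this happens for every $k$. But the Hilbert series of $R$ is $(1+T)^p$ times
that of $R_1$, and $2^p>2$. So the codimension of the space of all $\Im h$ among
the real polynomials of weight $k$ tends to infinity.
\end{Rem}

\end{document}
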